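\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Dt}{\widetilde{\mathcal{D}}}
\newcommand{\F}{\mathcal{F}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{alphtheorem}{Theorem}
\renewcommand{\thealphtheorem}{\Alph{alphtheorem}}
\newtheorem{alphcor}[alphtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\title[Fundamental groups of log canonical singularities]{The structure of fundamental groups of log canonical singularities}
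\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fundamental groups, log canonical singularities, Calabi--Yau pairs, dual complexes}
\subjclass[2020]{Primary 14B05, 14F35; Secondary 14E30, 20F34}

\begin{document}

\begin{abstract}
We describe the regional fundamental group of a log canonical singularity of any dimension. It has a normal subgroup that is virtually nilpotent of length at most two, and the quotient is the orbifold fundamental group of the dual complex. We deduce that the group is virtually polycyclic at a log canonical center of regularity at most one, and residually finite in dimension three. For singularities and for projective log Calabi--Yau pairs alike, we show that the loops around the reduced boundary generate an abelian normal subgroup. Finally, we classify the aspherical log Calabi--Yau manifolds.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
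\tableofcontents

\section{Introduction}

The local topology of the singularities of the minimal model program tends to mirror the global topology of varieties of non-negative curvature. For Kawamata log terminal (klt) singularities the parallel is exact. After work of Xu \cite{Xu14} and Tian--Xu \cite{TX17}, Braun \cite{Bra21} proved that their regional fundamental groups are finite, as are the orbifold fundamental groups of klt Fano pairs. At the other extreme, every finitely presented group is the fundamental group of the link of some isolated singularity \cite{KK14}.

The global counterparts of log canonical (lc) singularities are log Calabi--Yau pairs. Gachet, Liu and Moraga \cite{GLM23} showed that their orbifold fundamental groups are virtually nilpotent in dimension two, and conjectured an effective version of this in all dimensions. Following \cite{FGSW26,BF26} in the klt case, Fu and Song \cite{FS26} have now proved virtual nilpotency in every dimension.

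Here the parallel breaks down. The group of a surface cusp is solvable but not virtually nilpotent. Koll\'ar \cite{Kol11} found isolated lc threefold singularities whose groups surject onto surface groups. Figueroa and Moraga \cite{FM23}, who studied these groups up to dimension four, realized all finitely generated free groups. The purpose of this article is to show that, in every dimension, the dual complex accounts for the entire difference between the local and the global situation.

\subsection{Main results}
Our arguments apply to fibrations as well as to singularities. A \emph{log Calabi--Yau germ} consists of an lc pair $(X,\Delta)$, a projective contraction $f\colon X\to Z$ onto a normal variety of positive dimension, and a closed point $z\in Z$, such that:
\begin{itemize}
\item $K_X+\Delta\sim_{\qq}0$ over $Z$;
\item some lc center of $(X,\Delta)$ is contained in $f^{-1}(z)$;
\item every prime divisor contained in $f^{-1}(z)$ has coefficient one in $\Delta$.
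\end{itemize}
Its \emph{regional fundamental group} is $\pi_1^{\rm orb}(f^{-1}(V),\Delta)$, for a small ball $V$ around $z$. The main case is $f=\mathrm{id}$, which gives the group $\pi_1^{\rm reg}(X,\Delta;x)$ at an lc center $x$. Every lc singularity of dimension at least two can be brought to this form without changing its group (Lemma \ref{lem:center}).

We denote by $\D_z$ the part of the dual complex that lies over $z$, that is, the union of the open cells whose strata are mapped to $z$. Its dimension $r$ is the \emph{regularity} of the germ. For an isolated non-klt singularity, $\D_z$ is the whole dual complex.

\begin{alphtheorem}\label{thm:main}
Let $\Gamma$ be the regional fundamental group of a log Calabi--Yau germ of dimension $n$ and regularity $r$. Then $\Gamma$ has normal subgroups $I\subset N$ with the following properties.
\begin{enumerate}
\item The group $I$ is abelian of rank at most $r+1$, is central in $N$, and contains the loops around all branches of $\lfloor\Delta\rfloor$.
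\item The group $N/I$ has a free abelian subgroup of finite index and of rank at most $2(n-r-1)$.
\item The group $\Gamma/N$ acts faithfully and properly on a simply connected pseudomanifold of dimension $r$, possibly with boundary, and the quotient is $\D_z$.
\end{enumerate}
\end{alphtheorem}

Thus $N$ is virtually nilpotent of length at most two and rank at most $2n-r-1$, and $\Gamma/N$ is the fundamental group of an orbispace structure on $\D_z$ with finite isotropy groups. If $r=n-1$, then $N=I$ is abelian. In low regularity, this leaves few possibilities, whatever the dimension.

\begin{alphtheorem}\label{thm:low}
In the situation of Theorem \ref{thm:main}, the group $\Gamma$ is virtually polycyclic if $r\le1$. If $r=2$, then $\Gamma/N$ is virtually free or virtually a closed surface group. In both cases $\Gamma$ is residually finite. In particular, $\pi_1^{\rm reg}(X,\Delta;x)$ is residually finite for every lc pair of dimension at most three and every $x\in X$.
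\end{alphtheorem}

Koll\'ar's examples show that the bound $r\le 1$ in the first assertion is optimal.

\subsection{Loops around the boundary}
Part (1) of Theorem \ref{thm:main} does not require passing to a subgroup of finite index. It has a global version, which may be compared with the theorems of L\^e--Saito \cite{LS84} and Nori \cite{Nor83}. We assume neither that the ambient space is smooth nor that the components of the boundary are positive.

\begin{alphtheorem}\label{thm:abelian}
Let $\Gamma$ be the regional fundamental group of an $n$-dimensional lc singularity $(X,\Delta;x)$, or the orbifold fundamental group of an $n$-dimensional projective lc Calabi--Yau pair $(X,\Delta)$. Then the normal subgroup generated by the loops around $\lfloor\Delta\rfloor$ is abelian of rank at most $n$.

In particular, if $X$ is a simply connected projective manifold and $D$ is an anticanonical divisor such that $(X,D)$ is lc, then $\pi_1(X\setminus D)$ is abelian.
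\end{alphtheorem}

The next statement extends the results of \cite{Bra21,BFMS22} to boundaries with coefficient one. It is a local analogue of \cite[Conjecture 1]{GLM23}.

\begin{alphcor}\label{cor:klt}
For every $n$ there is a constant $c(n)$ with the following property. Let $(X,\Delta;x)$ be an $n$-dimensional lc singularity such that $(X,\Delta_0)$ is klt for some $\Delta_0\ge\Delta-\lfloor\Delta\rfloor$. Then $\pi_1^{\rm reg}(X,\Delta;x)$ has a normal abelian subgroup of rank at most $n$ and index at most $c(n)$.

The same holds for the fundamental group of the Milnor fiber of any $\qq$-Gorenstein smoothing of a semi-log canonical singularity of dimension $n-1$.
\end{alphcor}

The Heisenberg groups of \cite{CDY22,GLM23} come from $\cc^*$-bundles over elliptic curves, which are aspherical. We show that all aspherical examples are of this kind.

\begin{alphtheorem}\label{thm:aspherical}
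Let $X$ be a projective manifold and $D$ a simple normal crossing divisor with $K_X+D\sim_\qq0$. Then $X\setminus D$ is aspherical if and only if it has a finite \'etale cover that is a principal $(\cc^*)^k$-bundle over an abelian variety.
\end{alphtheorem}

We use the theorem of Fu and Song as an input. Like them, we obtain no bound in terms of $n$ on the index of the nilpotent subgroup. In particular, the effective form of \cite[Conjecture 2]{GLM23} is not settled here.

\subsection{Sketch of the proof of Theorem \ref{thm:main}}
We choose a dlt model on which the fiber over $z$ is a union of boundary divisors. The universal orbifold cover has a dual complex $\Dt$ of its own, on which $\Gamma$ acts. Since $\Gamma$ is not known to be residually finite, this cover cannot be approximated by algebraic ones. We proceed in three steps.

\smallskip
\noindent\underline{\textit{Step 1.}} The group of a neighborhood of a stratum is generated by the torus bundle over a dense open subset of that stratum (Section \ref{sec:adjunction}). This follows from the local Lefschetz theorem. It implies that the part of $\Dt$ over $z$ is simply connected. For a Koll\'ar component, a comparison of this kind underlies the global-to-local arguments of \cite{TX17,Bra21}.

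\smallskip
\noindent\underline{\textit{Step 2.}} The link of a cell over $z$ depends only on a projective Calabi--Yau pair, whose group is virtually nilpotent. Hence each link \emph{can} be studied through finite covers (Section \ref{sec:global}). There we use Koll\'ar's $\pp^1$-links \cite[Section 4.4]{Kol13}, and we follow the treatment of covers of dual complexes by Koll\'ar and Xu \cite{KX16}.

\smallskip
\noindent\underline{\textit{Step 3.}} A cell of codimension one over $z$ lies in at most two maximal cells. These have the same stabilizer, and the loops attached to their vertices generate the same group. By connectedness, these two groups do not depend on the maximal cell, so they are normal. They are $N$ and $I$.

\section{Preliminaries}

We work over $\cc$, with rational boundaries, and follow the terminology of \cite{Kol13}. A projective pair $(X,\Delta)$ is \emph{Calabi--Yau} if $K_X+\Delta\sim_\qq0$. The \emph{rank} of a group is its least number of generators.

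\subsection{Admissible coverings}
For a prime divisor $P$, let $\gamma_P$ be a small loop around $P$. The group $\pi_1^{\rm orb}(X,\Delta)$ is the quotient of $\pi_1(X_{\rm reg}\setminus\operatorname{Supp}\Delta)$ by the relations $\gamma_P^m=1$. Here $P$ has coefficient $b<1$, and $m$ is the largest integer with $1-\frac1m\le b$. The definition also makes sense for analytic open subsets of $X$. Deleting subsets of codimension two, or divisors of coefficient one, does not change the group. In particular, it is invariant under dlt modifications.

Taking $m$ maximal is not compatible with adjunction, so we use a more flexible notion.

\begin{definition}
Let $(Y,B)$ be a pair, $Y^\circ$ a smooth dense Zariski open subset, and $W$ a connected analytic open subset of $Y$. A homomorphism $\rho\colon\pi_1(W\cap Y^\circ)\to G$ is \emph{admissible} if, for every prime divisor $P$ of $W$ of coefficient $b<1$, the element $\rho(\gamma_P)$ has finite order $m$ with $1-\frac1m\le b$. A locally constant sheaf of sets is \emph{admissible} if its monodromy is.
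\end{definition}

In particular $\rho(\gamma_P)=1$ when $b<\frac12$. Suppose that $W=Y$ is projective, that $(Y,B)$ is lc Calabi--Yau, and that $\rho$ is surjective and admissible. A normal subgroup of finite index of $G$ then defines a finite Galois cover $(Y',B')\to(Y,B)$, where $K_{Y'}+B'$ is the pullback of $K_Y+B$. By the ramification formula, $B'$ is effective, $(Y',B')$ is lc Calabi--Yau, and the restriction of $\rho$ is admissible for it.

\subsection{Results that we use}

\begin{theorem}[{\cite[Theorem 1.3]{FS26}}]\label{thm:FS}
Let $(Y,B)$ be a projective lc Calabi--Yau pair. The image of every admissible homomorphism from $\pi_1(Y^\circ)$ is virtually nilpotent.
\end{theorem}

Indeed, the group considered in \cite[Section 1.2]{FS26} is defined for any choice of positive integers $m_i$ with $m_i(1-b_i)\le1$.

\begin{theorem}[Local Lefschetz theorem; {\cite{HL88}, \cite[Part II, 1.3]{GM88}}]\label{thm:HL}
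Let $(\Sigma,y)$ be an analytic germ in $\cc^M$, and $\Sigma^\circ$ the complement of a closed analytic subset. Assume that $\Sigma^\circ$ is smooth of pure dimension $d$. Let $h$ be a holomorphic function vanishing at $y$, and let $L^\circ$ be the intersection of $\Sigma^\circ$ with a small sphere around $y$. Then the pair $(L^\circ,L^\circ\cap\{|h|<\delta\})$ is $(d-2)$-connected for small $\delta>0$.
\end{theorem}

\begin{theorem}[Connectedness; {\cite[Proposition 4.37]{Kol13}}]\label{thm:conn}
If the non-klt locus of a projective lc Calabi--Yau pair is disconnected, then the pair has exactly two lc places.
\end{theorem}

\begin{lemma}\label{lem:alb}
Let $(Y,B)$ be a projective dlt Calabi--Yau pair. Its Albanese morphism $\alpha\colon Y\to A$ is surjective with connected fibers, and it maps every lc center onto $A$.
\end{lemma}

\begin{proof}
The Albanese map is a morphism because $Y$ has rational singularities. The first assertion is due to Zhang \cite{Zha05}. For the second, which is in \cite{KX16}, we may assume that $Y$ is $\qq$-factorial. Let $E$ be a component of $\lfloor B\rfloor$. A $(K_Y+B-\varepsilon E)$-MMP ends with a Mori fiber space on which $E$ is relatively ample. All its steps are over $A$, since $A$ contains no rational curve. Hence $\alpha(E)=\alpha(Y)$. This argument applies to any morphism to an abelian variety, so we conclude by adjunction and induction.
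\end{proof}

\subsection{Models of a germ}

\begin{lemma}\label{lem:center}
Let $(X,\Delta;x)$ be an lc singularity of dimension at least two. There is $\Delta'\ge\Delta$ such that $(X,\Delta')$ is lc near $x$, the point $x$ is an lc center, and $\pi_1^{\rm reg}(X,\Delta';x)=\pi_1^{\rm reg}(X,\Delta;x)$.
\end{lemma}

\begin{proof}
Let $t\ge0$ be the lc threshold of the maximal ideal $\mathfrak m_x$. Take $k>2t$ and general members $H_1,\dots,H_k$ of $\mathfrak m_x$, and put $\Delta'=\Delta+\frac tk\sum H_i$. The new components have coefficient less than $\frac12$, so the group is unchanged.
\end{proof}

\begin{lemma}\label{lem:model}
Every log Calabi--Yau germ has a crepant birational model $g\colon(Y,B)\to Z$ that is $\qq$-factorial and dlt, has the same regional fundamental group, and on which $g^{-1}(z)$ is a union of components of $\lfloor B\rfloor$.
\end{lemma}

\begin{proof}
Take a $\qq$-factorial dlt modification $(Y_1,B_1)$ with a component $E_1$ of $\lfloor B_1\rfloor$ lying over $z$. We have $K_{Y_1}+B_1-E_1\sim_\qq-E_1$ over $Z$, and this divisor is trivial on the general fiber. By \cite[Theorem 1.1]{Bir12} or \cite[Theorem 1.6]{HX13}, an MMP for it ends with a model $g_2\colon Y_2\to Z$ on which $-E_2$ is relatively semiample. Here $E_2$ is the transform of $E_1$.

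All contracted curves meet the transform of $E_1$ positively. Hence $E_1$ is not contracted, and $Y_1\dashrightarrow Y_2$ is an isomorphism outside the fibers over $z$. All divisors in these fibers have coefficient one, so the group is unchanged.

For $k$ sufficiently divisible, $\mathcal O_{Y_2}(-kE_2)$ is generated by its pushforward, which is an ideal contained in $\mathfrak m_z$. Therefore $g_2^{-1}(z)=E_2$ as sets. Let $(Y,B)$ be a $\qq$-factorial dlt modification of $(Y_2,B_2)$. Then $g^{-1}(z)$ is the support of the pullback of $E_2$, and all its components have coefficient one.
\end{proof}

We compute $\D_z$ on such a model.

\subsection{The developed dual complex}\label{subsec:dev}
Let $(Y,B)$ be a dlt pair such that the components of $\lfloor B\rfloor$ are $\qq$-Cartier. A \emph{stratum} is an lc center or $Y$ itself. Adjunction gives a dlt pair $(S,B_S)$ on every stratum $S$. The components of $\lfloor B_S\rfloor$ are again $\qq$-Cartier, because an intersection of components of $\lfloor B\rfloor$ is a disjoint union of strata.

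Fix a smooth Zariski open set $Y^\flat$ that meets every stratum, and on which $B$ is reduced with simple normal crossings. Let $S^\circ$ be the complement in $S\cap Y^\flat$ of all smaller strata. In particular $Y^\circ=Y^\flat\setminus\lfloor B\rfloor$.

Let $W\subset Y$ be a connected analytic open set and $\rho\colon\pi_1(W\cap Y^\circ)\to G$ a surjection. The real oriented blow-up of $W\cap Y^\flat$ along the components of $\lfloor B\rfloor$ is a manifold with corners, with interior $W\cap Y^\circ$. Over a stratum $S^\circ$ of codimension $k$ it is a principal $(S^1)^k$-bundle. The Galois covering defined by $\rho$ extends to this manifold with corners.

\begin{definition}
The \emph{development} $\Dt$ of $\rho$ is the dual complex of this covering. It has one $(k-1)$-simplex for each connected open face of codimension $k$, with the evident incidences. The interior corresponds to the empty cell. The maximal cells are called \emph{chambers}.
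\end{definition}

The group $G$ acts on $\Dt$, and the quotient is the dual complex of $\lfloor B\rfloor\cap W$. Let $G_\tau$ be the stabilizer of a cell $\tau$. It is the image of the fundamental group of the torus bundle below $\tau$. It fixes each vertex of $\tau$, since these lie over distinct divisors.

For a vertex $v$, lifting a circle fiber to the face $v$ gives an element $\gamma_v\in G$, and $g\gamma_vg^{-1}=\gamma_{gv}$ for all $g\in G$. Hence
\[
I_\tau:=\langle\gamma_v\mid v\text{ is a vertex of }\tau\rangle
\]
is a central subgroup of $G_\tau$.

If $\tau$ lies over a stratum $S\subset W$, we obtain a surjection
\[
\rho_\tau\colon\pi_1(S^\circ)\longrightarrow G_\tau/I_\tau .
\]
Consider the closure of the face $\tau$, and collapse each connected component of the preimage of a torus fiber to a point. The result is the covering, defined by $\rho_\tau$, of the real oriented blow-up of $S\cap Y^\flat$. This shows the following.

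\begin{lemma}\label{lem:link}
The link of $\tau$ in $\Dt$ is the development of $\rho_\tau$ for $(S,B_S)$. The groups attached to a cell $\sigma\supset\tau$, seen as a cell of this link, are $G_\sigma/I_\tau$ and $I_\sigma/I_\tau$.
\end{lemma}

We call a locally finite complex, or an open union of open cells in a complex, a \emph{pseudomanifold} of dimension $r$ if it is locally finite and the following holds. All chambers have dimension $r$, each $(r-1)$-cell lies in at most two chambers, and any two chambers are joined by a chain of chambers in which consecutive ones share an $(r-1)$-cell. For $r=0$ this means one or two points.

\section{Adjunction for fundamental groups}\label{sec:adjunction}

We keep the notation of Subsection \ref{subsec:dev}. No Calabi--Yau assumption is needed in this section. Write $j\colon Y^\circ\to Y$ and $j_S\colon S^\circ\to S$ for the inclusions, and restrict everything to $W$.

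For a locally constant sheaf of sets $\F$ on $Y^\circ$, put $\F_S:=(j_*\F)|_{S^\circ}$. This sheaf is locally constant. Its stalk consists of the elements fixed by the loops around the divisors that contain $S$.

\begin{proposition}\label{prop:adjunction}
Let $\F$ be admissible for $(Y,B)$, and let $S$ be a stratum. Then $\F_S$ is admissible for $(S,B_S)$, and the natural map
\[
(j_*\F)|_S\longrightarrow (j_S)_*\F_S
\]
is an isomorphism.
\end{proposition}

\begin{proof}
By induction on the codimension, we may assume that $S=E$ is a divisor. The map is injective. Indeed, as $Y$ is normal, every point has arbitrarily small neighborhoods whose intersection with $Y^\circ$ is connected.

Choose an algebraic Whitney stratification of $Y$ such that $Y^\circ$, $E$ and $E^\circ$ are unions of its pieces. We prove surjectivity at $y\in E$ by induction on the codimension $d$ of the piece containing $y$. By local topological triviality, we may take $y$ general in its piece. Let $\Sigma$ be a general transversal slice at $y$, of dimension $d$, and $L$ its link. A neighborhood of $y$ is then homeomorphic to the product of a ball and the cone over $L$, compatibly with the pieces.

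\smallskip
\noindent\underline{\textit{Case 1:}} $d=1$. Then $y\in E^\circ$, and there is nothing to prove.

\smallskip
\noindent\underline{\textit{Case 2:}} $d=2$. We check admissibility here as well. If $y$ lies on a second component of $\lfloor B\rfloor$, then $y\in Y^\flat$. Both stalks are then the fixed sets of the local group $\zz^2$, and the coefficient of $B_E$ along the piece is one.

Otherwise $(\Sigma,B|_\Sigma)$ is a plt surface germ. By their classification \cite[Section 3.3]{Kol13}, we have $\Sigma\simeq\cc^2_{u,v}/\mu_\ell$, where the action is free outside the origin and $E$ is the image of $\{v=0\}$. Let $\sum b_iC_i$ be the pullback of $B-E$ to $\cc^2$. The coefficient of $B_E$ along the piece is
\[
b=1-\frac1\ell+\frac1\ell\sum_i b_i\,\bigl(C_i\cdot\{v=0\}\bigr)<1 .
\]
So at most one branch $C_i$ has $b_i\ge\frac12$. Such a branch is smooth, transversal to $\{v=0\}$ and $\mu_\ell$-invariant, and we may assume that it is $\{u=0\}$. The monodromy of $\F$ is trivial around every curve other than the two axes. Hence $\F$ extends, near the origin, to $\{uv\ne0\}/\mu_\ell$.

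This space retracts onto the torus lying over a small loop around $y$ in $E\cap\Sigma$. Therefore both stalks are the fixed sets of the fundamental group of this torus.

The loop around $\{u=0\}$ in $\cc^2$ has monodromy of some order $m$, where $1-\frac1m\le b_i$, or $m=1$ if there is no such branch. It projects to the $\ell$-th power of the loop around $y$. Hence the order of the monodromy of $\F_E$ divides $\ell m$. Since $1-\frac1{\ell m}\le b$, the sheaf $\F_E$ is admissible.

\smallskip
\noindent\underline{\textit{Case 3:}} $d\ge3$. Let $s$ be a section of $(j_E)_*\F_E$ near $y$. The points of $L\cap E$ lie in pieces of smaller codimension. By induction, $s$ defines a section of $j_*\F$ on the compact set $L\cap E$, and hence on a neighborhood of it.

Let $h$ be a local equation of a Cartier multiple of $E$. We have obtained a section of $\F$ on $L\cap Y^\circ\cap\{|h|<\delta\}$ for some $\delta>0$. By Theorem \ref{thm:HL}, the inclusion of this set in $L\cap Y^\circ$ is bijective on $\pi_0$ and surjective on $\pi_1$. So the section extends to $L\cap Y^\circ$. By the conical structure it extends to a section of $j_*\F$ near $y$. This section maps to $s$, since the two agree on $L\cap E^\circ$.
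\end{proof}

By a \emph{regular neighborhood} of a compact subvariety, we mean its open star in the barycentric subdivision of a triangulation of a neighborhood. We require the subvariety, the strata and $Y\setminus Y^\circ$ to be subcomplexes. A regular neighborhood can be shrunk into any smaller neighborhood by an isotopy that preserves these subcomplexes.

\begin{corollary}\label{cor:tube}
Assume that $\rho$ is admissible, and let $S\subset W$ be a projective stratum.
\begin{enumerate}
\item For every cell $\tau$ over $S$, the homomorphism $\rho_\tau$ is admissible for $(S,B_S)$.
\item Let $\Omega_S\subset W$ be a regular neighborhood of $S$. In the covering defined by $\rho$, the connected components of the preimage of $\Omega_S\cap Y^\circ$ correspond bijectively to the cells over $S$.
\end{enumerate}
\end{corollary}

\begin{proof}
Every $G$-set defines an admissible sheaf $\F$.

For (1), take the $G$-set $G/I_\tau$. The stalk of $\F_S$ contains $G_\tau/I_\tau$, on which $\pi_1(S^\circ)$ acts by translation through $\rho_\tau$. Since $\F_S$ is admissible, so is $\rho_\tau$.

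For (2), take the $G$-set $G/G_\tau$. The trivial coset defines a global section of $\F_S$. By Proposition \ref{prop:adjunction}, it gives a section of $j_*\F$ on $S$, hence on a neighborhood of $S$, and hence on $\Omega_S$. So the image of $\pi_1(\Omega_S\cap Y^\circ)$ is contained in $G_\tau$. The opposite inclusion is clear. Both sets in (2) are therefore identified with $G/G_\tau$.
\end{proof}

\section{Developments of projective Calabi--Yau pairs}\label{sec:global}

Throughout this section, $(S,B)$ is a projective dlt Calabi--Yau pair as in Subsection \ref{subsec:dev}. We fix an admissible surjection $\rho\colon\pi_1(S^\circ)\to G$, with development $\Dt$. The group $G$ is finitely generated, and it is virtually nilpotent by Theorem \ref{thm:FS}. The main result of this section is the following.

\begin{proposition}\label{prop:global}
Assume that $\lfloor B\rfloor\ne0$. Then $\Dt$ is a finite pseudomanifold, and the groups $G_\sigma$ and $I_\sigma$ do not depend on the chamber $\sigma$. In particular they are normal in $G$, and $G_\sigma$ has finite index.
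\end{proposition}

We first record the klt case, for which see also \cite{BF26}.

\begin{lemma}\label{lem:klt}
If $\lfloor B\rfloor=0$, then $G$ has a free abelian subgroup of finite index and of rank at most $2\dim S$.
\end{lemma}

\begin{proof}
After a finite cover, we may assume that $G$ is torsion-free nilpotent. The loops around all divisors of $S$ then die in $G$. So do the loops around the exceptional divisors of a resolution $S'\to S$, since the regional groups of klt singularities are finite \cite{Bra21}. Hence $G$ is a quotient of $\pi_1(S')$.

The Albanese map of $S'$ is surjective by Lemma \ref{lem:alb}. By Campana's theorem \cite{Cam95}, every torsion-free nilpotent quotient of $\pi_1(S')$ is then abelian. Its rank is at most $b_1(S')\le2\dim S$.
\end{proof}

\begin{lemma}\label{lem:connected}
If $\dim\Dt\ge1$, then $\Dt$ is connected. If $\dim\Dt=0$, then $\Dt$ has at most two points.
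\end{lemma}

\begin{proof}
By Malcev's theorem, every subgroup of $G$ is an intersection of subgroups of finite index. So finitely many given components of $\Dt$ remain distinct in $\Dt/K$ for some normal subgroup $K$ of finite index. As $\Dt/K$ is the development for $G/K$, we may assume that $G$ is finite.

Let $(S',B')$ be the associated cover. Its non-klt locus is $\lfloor B'\rfloor$, whose components are the vertices of $\Dt$. Suppose that two of them meet. Their intersection is a union of lc centers of $(S',B')$ \cite[Theorem 5.14]{Kol13}, each of which maps onto a stratum of $S$. So they meet at a point over $S^\flat$, and are therefore vertices of a common cell.

Thus $\Dt$ and $\lfloor B'\rfloor$ have the same connected components. If $\dim\Dt\ge1$, there are infinitely many lc places. Theorem \ref{thm:conn} now gives both assertions.
\end{proof}

\begin{lemma}\label{lem:wall}
If $\Dt$ consists of two points $v$ and $v'$, then $G_v=G_{v'}$ and $\gamma_v\gamma_{v'}=1$.
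\end{lemma}

\begin{proof}
An element fixing one of the two points fixes the other. So $H:=G_v=G_{v'}$ has index at most two, and $\gamma_v,\gamma_{v'}$ lie in its center. The cover $(S',B')$ defined by $H$ is therefore unramified along $\lfloor B\rfloor$. It is plt, and $\lfloor B'\rfloor$ has two disjoint components $D$ and $D'$, with loops $\gamma_v$ and $\gamma_{v'}$.

We argue as in \cite[Proposition 4.37]{Kol13}. Take a small $\qq$-factorialization and run a $(K_{S'}+B'-\varepsilon(D+D'))$-MMP. At each step $D$ and $D'$ stay disjoint, since they are the only lc places. Neither is contracted, since $D+D'$ is positive on the contracted rays.

The MMP ends with a Mori fiber space on which one of the two divisors, say $D$, is relatively ample. Then $D'$ contains no contracted curve. So the general fiber $F$ is $\pp^1$, and $D'$ is horizontal too. As $B'\cdot F=2$, the curve $F$ meets each of $D$ and $D'$ once, transversally, and it meets no other component of $B'$.

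Since $F$ avoids any given subset of codimension two, we may regard it as a curve in the smooth locus of $S'$. The cylinder $F\setminus(D\cup D')$ shows that $\gamma_v$ is conjugate to $\gamma_{v'}^{-1}$ in $H$. Both are central, so they are equal.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:global}]
We argue by induction on $\dim S$, and leave finiteness for the end. If $\dim\Dt=0$, Lemmas \ref{lem:connected} and \ref{lem:wall} give the result.

Assume that $\dim\Dt\ge1$. Then $\Dt$ is connected, so the link of every vertex $v$ is non-empty. By Lemma \ref{lem:link} and Corollary \ref{cor:tube}(1), the induction hypothesis applies to this link. Hence the link is a pseudomanifold, and all chambers containing $v$ have the same dimension and the same groups $G_\sigma$ and $I_\sigma$. Two adjacent vertices lie in a common chamber. By connectedness, all chambers of $\Dt$ have the same dimension and the same groups, and they satisfy the chain conditions in the definition of a pseudomanifold.

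Put $N=G_\sigma$. This subgroup is normal and contains every $\gamma_v$. It remains to show that $G/N$ is finite. If not, then since $G/N$ is virtually nilpotent, there are a normal subgroup $G'\supset N$ of finite index and a non-zero homomorphism $a\colon G'\to\zz$ vanishing on $N$.

The cover $(S',B')$ defined by $G'$ is \'etale over $S^\flat$, hence dlt. The loop around any prime divisor of $S'$ has finite order or lies in $N$. So $a$ is a non-zero class in $H^1(S'_{\rm reg},\qq)$. This group equals the first cohomology of a resolution, because the exceptional divisors have linearly independent cohomology classes. Thus $a$ is pulled back from the Albanese variety $A$ of $S'$.

Let $T$ be a minimal stratum of $(S',B')$. Loops in $T^\circ$ lift to the torus bundle over $T^\circ$, whose image in $G$ is $N$. Hence $a$ vanishes on $T^\circ$. But $T$ maps onto $A$ by Lemma \ref{lem:alb}, so $H^1(A,\qq)\to H^1(T^\circ,\qq)$ is injective. This is a contradiction.
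\end{proof}

\section{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $g\colon(Y,B)\to Z$ be as in Lemma \ref{lem:model}, and write $g^{-1}(z)=E_1\cup\dots\cup E_s$. Choose regular neighborhoods $\Omega_i$ of the $E_i$ from a single triangulation. Every connected component of an intersection of the $\Omega_i$ is then a regular neighborhood of a stratum. The union $\Omega=\bigcup\Omega_i$ is a regular neighborhood of $g^{-1}(z)$, so $\Gamma=\pi_1^{\rm orb}(\Omega,B)$.

The natural surjection $\rho\colon\pi_1(\Omega\cap Y^\circ)\to\Gamma$ is admissible. Let $\widetilde U$ be the corresponding covering and $\Dt$ its development. Call a cell \emph{vertical} if its stratum lies over $z$. Such a stratum is a projective Calabi--Yau pair. A cell is vertical exactly when one of its vertices is. Moreover, every cell is a face of a vertical one, because every connected component of a stratum in $\Omega$ meets $g^{-1}(z)$.

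Let $\Dt_z$ be the union of the open vertical cells, so that $\Dt_z/\Gamma=\D_z$. It retracts by deformation onto the full subcomplex $\mathcal C$ spanned by the vertical vertices.

\smallskip
\noindent\underline{\textit{Step 1:}} The complex $\mathcal C$ is connected and simply connected.

Cover $\widetilde U$ by the preimages of the $\Omega_i$. By Corollary \ref{cor:tube}(2), the connected components of their intersections are exactly the cells of $\mathcal C$. In other words, $\mathcal C$ is the nerve of this cover. Hence $\mathcal C$ is connected, and a partition of unity gives a map $\widetilde U\to\mathcal C$. This map is surjective on $\pi_1$, since every closed edge path can be followed by a loop in $\widetilde U$.

On the other hand, $\pi_1(\widetilde U)=\ker\rho$ is normally generated by the lifts of the small loops $\gamma_P^m$ that define $\Gamma$. Each of these lies over a single $\Omega_i$. So it is mapped into the open star of a vertex of $\mathcal C$, which is contractible. Therefore $\pi_1(\mathcal C)=1$.

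\smallskip
\noindent\underline{\textit{Step 2:}} The groups $G_\sigma$ and $I_\sigma$ do not depend on the chamber $\sigma$.

If a vertical vertex has empty link, then it is all of $\Dt$ by Step 1, and there is nothing to prove. Otherwise, by Lemma \ref{lem:link} and Corollary \ref{cor:tube}(1), Proposition \ref{prop:global} applies to the link of every vertical vertex $v$. That link is thus a finite pseudomanifold, and the chambers containing $v$ all have the same groups.

Every chamber has a vertical vertex, adjacent vertices lie in a common chamber, and $\mathcal C$ is connected. This proves the claim. It also shows that $\Dt_z$ is a pseudomanifold, necessarily of dimension $r$.

\smallskip
\noindent\underline{\textit{Step 3:}} Conclusion.

Put $N=G_\sigma$ and $I=I_\sigma$. Both are normal, since $\Gamma$ permutes the chambers. The group $I$ is central in $N$, has $r+1$ generators, and contains every $\gamma_v$. Every lc place is monomial at the generic point of a stratum, so its loop lies in $I$ as well. This proves (1).

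The stratum $S$ below a chamber carries a klt Calabi--Yau pair of dimension $n-r-1$, and $\rho_\sigma\colon\pi_1(S^\circ)\to N/I$ is an admissible surjection. Lemma \ref{lem:klt} gives (2).

Finally, $N$ acts trivially on $\Dt_z$, and $\Gamma/N$ acts freely on the set of chambers. A vertical cell lies in finitely many chambers, so its stabilizer in $\Gamma/N$ is finite. The action is therefore faithful and proper. Together with Step 1, this proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}]
If $r\le1$, then $\Dt_z$ is a point or an interval. So $\Gamma/N$ is virtually cyclic. Hence $\Gamma$ is virtually polycyclic, and in particular residually finite.

Let $r=2$. By Proposition \ref{prop:global}, the link of a vertical vertex is a circle or a segment. So $\Dt_z$ is a simply connected surface, possibly with boundary. The finitely generated group $\Gamma/N$ acts properly on its interior, which is a plane or a sphere. It is therefore virtually free or virtually a closed surface group.

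Let $N'$ be a characteristic subgroup of finite index of $N$. Then $\Gamma/N'$ is an extension of $\Gamma/N$ by a finite group. Centralizing that finite group, we find a subgroup of finite index that is a finite central extension of a free group or of an orientable surface group. Such an extension splits over a subgroup of finite index. Hence $\Gamma/N'$ is residually finite. The subgroups $N'$ have trivial intersection, so $\Gamma$ is residually finite.

The last assertion is clear for curves. In dimensions two and three it follows from Lemma \ref{lem:center}, since $r\le n-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
The local case is clear for $n=1$. For $n\ge2$, Lemma \ref{lem:center} and Theorem \ref{thm:main}(1) show that the loops lie in a normal abelian subgroup of rank at most $n$. In the projective case the same holds by Proposition \ref{prop:global}, applied to a $\qq$-factorial dlt modification. If $X$ is smooth and simply connected, then $\pi_1(X\setminus D)$ is normally generated by the loops around $D$.
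\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:klt}]
Let $\Gamma=\pi_1^{\rm reg}(X,\Delta;x)$. Its quotient by the abelian subgroup of Theorem \ref{thm:abelian} is $\pi_1^{\rm reg}(X,\Delta-\lfloor\Delta\rfloor;x)$, which is finite by \cite[Theorem 1]{Bra21}. So $\Gamma$ is virtually abelian, hence residually finite.

Let $G$ be a finite quotient of $\Gamma$. For small $\varepsilon>0$, the klt boundary $(1-\varepsilon)\Delta+\varepsilon\Delta_0$ dominates the branch divisor of the associated cover. Thus $G$ acts faithfully on an $n$-dimensional klt singularity. By the Jordan property of such singularities \cite{BFMS22}, it has a normal abelian subgroup of rank at most $n$ and index at most $c(n)$. Indeed, an invariant Koll\'ar component is rationally connected. So a subgroup of bounded index fixes a point of an equivariant log resolution, by \cite[Theorem 4.2]{PS16} and \cite{Bir21}, and Jordan's theorem applies to the tangent space.

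We pass to the limit as in \cite[Section 4]{GLM23}. The group $\Gamma$ has finitely many normal subgroups of index at most $c(n)$. Hence one of them has abelian image of rank at most $n$ in every finite quotient of $\Gamma$. By residual finiteness, it is itself abelian of rank at most $n$.

Now let $t\colon(X,x)\to(\cc,0)$ be a $\qq$-Gorenstein smoothing of a semi-log canonical singularity $X_0$. The pair $(X,X_0)$ is lc by inversion of adjunction \cite[Theorem 4.9]{Kol13}. The variety $X$ is klt, because the Cartier divisor $X_0$ contains its singular locus. By the Milnor fibration, the fundamental group of the Milnor fiber is the kernel of $t_*\colon\pi_1^{\rm reg}(X,X_0;x)\to\zz$. So the first part applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:aspherical}]
Torus bundles over abelian varieties are aspherical. Conversely, assume that $U=X\setminus D$ is aspherical, and put $n=\dim X$ and $\Gamma=\pi_1(U)$. If $D=0$, the Beauville--Bogomolov decomposition gives the result. So let $D\ne0$, and let $r$ be the dimension of its dual complex.

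The normal subgroup $I=I_\sigma$ of Proposition \ref{prop:global} is the kernel of $\Gamma\to\pi_1(X)$. It is central in the subgroup of finite index $G_\sigma$, and Lemma \ref{lem:klt} applies to $G_\sigma/I$. After replacing $X$ by a finite \'etale cover, we may therefore assume that $K_X+D\sim0$, that $I$ is central, and that $\pi_1(X)\simeq\zz^{2q}$ with $q\le n-r-1$. As $U$ is aspherical, $\Gamma$ is torsion-free. So $I\simeq\zz^k$ with $k\le r+1$, and $q+k\le n$.

The Albanese morphism $\alpha\colon X\to A$ is an isomorphism on $\pi_1$. Let $\gamma_i\in I$ be the loops around the components $D_i$ of $D$. A homomorphism $\phi\colon I\to\zz$ turns $\Gamma$ into a central extension of $\pi_1(A)$ by $\zz$. This extension is the fundamental group of a circle bundle over $A$, with Euler class $e_\phi$, and $\alpha|_U$ lifts continuously to that bundle. The lift has winding number $\phi(\gamma_i)$ around $D_i$. Hence
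\[
\alpha^*e_\phi=\sum_i\phi(\gamma_i)[D_i].
\]
Since $\alpha$ is surjective, $e_\phi$ has type $(1,1)$. As $\mathrm{Pic}^0(A)=\mathrm{Pic}^0(X)$, there is a line bundle $L_\phi$ on $A$ with $\alpha^*L_\phi\simeq\mathcal O_X(\sum\phi(\gamma_i)D_i)$.

Letting $\phi$ run through a basis of $\mathrm{Hom}(I,\zz)$, we obtain a principal $(\cc^*)^k$-bundle $P\to A$ and a morphism $\psi\colon U\to P$ over $A$. It induces an isomorphism from $I$ to the fundamental group of a fiber, and hence an isomorphism on $\pi_1$. Both spaces are aspherical, so $\psi$ is a homotopy equivalence.

In particular $\psi^*$ is an isomorphism of mixed Hodge structures. The space $F^nH^n(U,\cc)=H^0(X,K_X+D)$ is non-zero, so $\dim P\ge n$, and hence $\dim P=n$. The logarithmic volume form of $P$ then pulls back to a non-zero section of $K_X+D$, which vanishes nowhere. Thus $\psi$ is \'etale.

Let $U_a$ be a general fiber of $U\to A$. It is connected, of dimension $k$ and of logarithmic Kodaira dimension zero. By \cite[Theorem 28]{Kaw81}, its quasi-Albanese map is dominant with irreducible general fibers. So the \'etale map $U_a\to(\cc^*)^k$ is a birational morphism followed by an isogeny. Every $D_i$ dominates $A$ by Lemma \ref{lem:alb}, so $\pi_1(U_a)$ maps onto $I$. The isogeny is therefore an isomorphism.

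It follows that $\psi$ is birational and \'etale, hence an open immersion. If $P\setminus U$ were non-empty of codimension $c$, then $H^{2c}(P,U)$ would be non-zero. Since $\psi$ is a homotopy equivalence, $U=P$.
\end{proof}

\section{Examples and Questions}

\begin{example}
The link of a cone over an abelian variety of dimension $n-1$ is a circle bundle with non-zero Euler class. Here $r=0$, $I\simeq\zz$, $N=\Gamma$ and $N/I\simeq\zz^{2n-2}$. So the length of $N$ and the rank in Theorem \ref{thm:main}(2) are optimal. The example also shows that Corollary \ref{cor:klt} needs its klt hypothesis.
\end{example}

\begin{example}
A cusp of Tsuchihashi \cite{Tsu83}, for instance a Hilbert modular cusp, has $\Gamma=\zz^n\rtimes\Lambda$. The group $\Lambda\subset\mathrm{GL}_n(\zz)$ acts freely, properly and cocompactly on the space of rays of an open convex cone in $\rr^n$. Here $r=n-1$ and $I=N=\zz^n$, and $\Dt_z$ is that space of rays. So the rank of $I$ is optimal, and $I$ need not be central in any subgroup of finite index of $\Gamma$. By Proposition \ref{prop:global}, the latter phenomenon does not occur for projective pairs.
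\end{example}

\begin{example}
Three concurrent lines in $\pp^2$ form an anticanonical divisor that is not lc. The fundamental group of its complement is free of rank two, and the regional group at the triple point is $F_2\times\zz$. Hence both cases of Theorem \ref{thm:abelian} fail without log canonicity.
\end{example}

We end with two questions.

\begin{question}
Let $x\in X$ be an isolated lc singularity of dimension $n$ with $I\simeq\zz^n$. Is it a finite quotient of a Tsuchihashi cusp?
\end{question}

\begin{question}
Does Theorem \ref{thm:main} have an analogue for tame fundamental groups in positive characteristic?
\end{question}

\end{document}
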